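\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,fullpage,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\g}{\mathfrak g}
\newcommand{\D}{\mathbf D}
\newcommand{\bB}{\mathbf B}
\newcommand{\bE}{\mathbf E}
\newcommand{\bK}{\mathbf K}
\newcommand{\bN}{\mathbf N}
\newcommand{\bT}{\mathbf T}
\newcommand{\mink}{\mathbf m}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cE}{\mathcal E}
\newcommand{\Egs}{\mathcal E_{GS}}
\newcommand{\ball}{\mathbb B}
\newcommand{\eps}{\epsilon}
\newcommand{\ls}{\lesssim}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\brk}[1]{\langle #1\rangle}
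\newcommand{\pfstep}[1]{\vskip.5em\noindent{\bf #1.}}

\begin{document}

\title{Bubbling and the threshold theorem for the Yang--Mills equation on curved spacetimes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the energy critical hyperbolic Yang--Mills equation on an arbitrary smooth globally hyperbolic spacetime of dimension $4+1$, with a compact structure group and smooth data of any size. We prove that the solution is globally smooth unless a harmonic Yang--Mills connection on $\R^4$ bubbles off. On a stationary spacetime it follows that the solution is globally smooth whenever its energy and the modulus of its characteristic number add up to less than twice the ground state energy. This constant is sharp.

On Minkowski space these are the regularity statements in the Dichotomy and Threshold Theorems of Oh and Tataru. Our proof needs neither the caloric gauge nor an induction on energy. Instead, Lorentz boosts reduce the concentration of a large amount of energy on a light cone to finitely many small energy problems.
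\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

In \cite{OT1}, Oh and Tataru used the Yang--Mills heat flow to construct the caloric gauge. This was the first step in their proof \cite{OT1,OT2,OT3,OT4} that a Yang--Mills wave on $\R^{1+4}$ can become singular only by concentrating a soliton. That conclusion is local and geometric, but its proof relies on Fourier analysis adapted to the flat light cone. The present paper has two aims:
\begin{itemize}
\item {\it To show that bubbling is the only obstruction to global regularity on every smooth globally hyperbolic spacetime of dimension $4+1$} (Theorem~\ref{t:dich}). No symmetry, smallness or decay is assumed, either of the metric or of the data.
\item {\it To prove global regularity below the sharp energy threshold on stationary spacetimes} (Theorem~\ref{t:thr}). These include $\R\times\Sigma$ for every complete oriented Riemannian four-manifold $\Sigma$.
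\end{itemize}
We first set up the equations. The results, their history and the method are described in Section~\ref{s:results}.

\subsection{Connections and curvature}
Let $\mathbf G$ be a compact noncommutative Lie group. Its Lie algebra $\g$ carries an invariant inner product $\brk{\cdot,\cdot}$, for which the maps $\ad(X)=[X,\cdot]$ are skew-symmetric. A connection on a principal $\mathbf G$-bundle is locally a $\g$-valued $1$-form $A$, with covariant derivative and curvature
\[
\D_\alpha=\partial_\alpha+\ad(A_\alpha),\qquad F_{\alpha\beta}=\partial_\alpha A_\beta-\partial_\beta A_\alpha+[A_\alpha,A_\beta].
\]
We write $d_A$ for the covariant exterior derivative, so that $d_AF=0$.

\subsection{The Yang--Mills equations}
Let $(\cM,g)$ be a smooth globally hyperbolic Lorentzian manifold of dimension $4+1$, and let $\Sigma$ be a smooth spacelike Cauchy hypersurface with future unit normal $\mathbf n$. The \emph{hyperbolic Yang--Mills equation} is
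\begin{equation}\label{ym}
d_A^*F=0 .
\end{equation}
Its initial data are a connection $a$ over $\Sigma$ and an electric field $e=\iota_{\mathbf n}F$, subject to the Gauss constraint $d_a^*e=0$. Choose a splitting $\cM=\R\times\Sigma$ as in \cite{BS}. In the temporal gauge $A_0=0$, \eqref{ym} becomes a semilinear symmetric hyperbolic system for $(A,F)$. Hence smooth data have a smooth local solution, which is unique in domains of dependence and can be continued while $F$ stays bounded; see \cite{EM,CS}.

A \emph{harmonic Yang--Mills connection} is a solution of \eqref{ym} on a domain in the Euclidean space $\R^4$. We regard those on all of $\R^4$ also as static solutions on Minkowski space $(\R^{1+4},\mink)$.

\subsection{Energy, scaling and criticality}
The energy-momentum tensor
\[
T_{\alpha\beta}=\brk{F_{\alpha\gamma},F_\beta{}^\gamma}-\tfrac14 g_{\alpha\beta}\brk{F_{\gamma\delta},F^{\gamma\delta}}
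\]
is divergence free. If $F=dt\wedge E+B$ in an orthonormal frame, then $T_{00}=\frac12(|E|^2+|B|^2)$, where $|B|^2=\sum_{j<k}|B_{jk}|^2$. For a connection $Q$ on $\R^4$ we define the energy and the characteristic number by
\[
\cE[Q]=\frac12\int|F|^2\,dx,\qquad \chi[Q]=\frac12\int\brk{F\wedge F}.
\]
Thus $|\chi[Q]|\le\cE[Q]$. In four space dimensions the energy is invariant under dilations. Magnifying a neighborhood of a point therefore flattens the metric, but does not make the solution small.

\section{The main results}\label{s:results}

\subsection{Known facts about connections in four dimensions}
We use two results from the elliptic theory.

\begin{theorem}[Uhlenbeck \cite{U1,U2}]\label{t:uhl}
There is $\eps_1>0$ with the following properties. A smooth connection on the closed unit ball $\ball\subset\R^4$ with $\|F\|_{L^2}\le\eps_1$ has a smooth gauge in which $d^*a=0$, the normal component of $a$ vanishes on $\partial\ball$, and $\|a\|_{H^1}\ls\|F\|_{L^2}$. An $H^1$ harmonic Yang--Mills connection with $d^*a=0$ is smooth in the interior. If moreover $\|F\|_{L^2(\ball)}\le\eps_1$, then $|F(0)|\ls\|F\|_{L^2(\ball)}$.
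\end{theorem}

Let $\Egs>0$ be the infimum of the energies of the non-flat harmonic Yang--Mills connections on $\R^4$.

\begin{theorem}[{\cite{GKS}; see \cite[\S6.2]{OT1} and \cite[\S6]{OT3}}]\label{t:gks}
If $Q$ is a non-flat harmonic Yang--Mills connection on $\R^4$, then either $\cE[Q]\ge2\Egs$ or $|\chi[Q]|=\cE[Q]\ge\Egs$.
\end{theorem}

\subsection{Large data theory on curved spacetimes}

\begin{definition}\label{d:bubble}
A solution $A$ \emph{bubbles off a soliton} at $p\in\cM$ if there are
\begin{itemize}
\item a non-flat harmonic Yang--Mills connection $Q$ on $\R^4$ of finite energy,
\item scales $r_n\to0$, and
\item embeddings $\Phi_n$ of balls exhausting $\R^{1+4}$ into the chronological past of $p$, which converge locally uniformly to $p$,
\end{itemize}
such that $r_n^{-2}\Phi_n^*g\to\mink$ in $C^\infty_{loc}$ and the following holds. Near each point of $\R^{1+4}$, after smooth gauge transformations, $\Phi_n^*A$ and its curvature converge strongly in $L^2$ to $Q$ and its curvature.
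\end{definition}

\begin{theorem}[Dichotomy Theorem]\label{t:dich}
Let $(\cM,g)$ be a smooth globally hyperbolic spacetime of dimension $4+1$. For any smooth Yang--Mills data on $\Sigma$, one of the following holds:
\begin{enumerate}
\item[(a)] The solution exists and is smooth in the whole future of $\Sigma$.
\item[(b)] There is a point $p$ in the future of $\Sigma$ such that the solution is smooth in $I^-(p)\cap J^+(\Sigma)$ and bubbles off a soliton at $p$.
\end{enumerate}
\end{theorem}

A local version is given in Theorem~\ref{t:local}.

Suppose now that $\cM$ is oriented and has a future directed Killing field $K$ with $g(K,K)\le-1$. Define the energy and the characteristic number of the data by
\[
\cE=\int_\Sigma T(K,\mathbf n),\qquad \chi=\frac12\int_\Sigma\brk{F\wedge F}.
\]
We will see that the second integrand is dominated by the first.

\begin{theorem}[Threshold Theorem]\label{t:thr}
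On such a spacetime, all smooth data with
\[
\cE+|\chi|<2\Egs
\]
have a smooth solution on all of $\cM$. In particular, this holds if $\chi=0$ and $\cE<2\Egs$.
\end{theorem}

\begin{remark}[Sharpness and scope]
The constant $2\Egs$ cannot be increased. On Minkowski space there are blow-up solutions with $|\chi|=\Egs$ and energy arbitrarily close to $\Egs$; see \cite{RR} and the discussion in \cite[\S1]{OT4}. Our theorems concern the regularity of smooth solutions. The flat results of \cite{OT4} also cover rough data and scattering, which we do not address.
\end{remark}

\begin{remark}[Earlier work]
In the subcritical dimension $3+1$, global regularity is due to Eardley--Moncrief \cite{EM} on Minkowski space and to Chru\'sciel--Shatah \cite{CS} on globally hyperbolic spacetimes; see also \cite{KM,Gh}. Theorem~\ref{t:dich} is the counterpart of \cite{CS} in the critical dimension.

On Minkowski space, the small data theory of gauge fields at critical regularity began in high dimensions \cite{RT,KS}. It reached dimension $4+1$ in \cite{KST} for the Maxwell--Klein--Gordon equation and in \cite{KT} for the Yang--Mills equation. The large data theory \cite{OT1,OT2,OT3,OT4} follows the strategy of Sterbenz--Tataru \cite{ST} for wave maps. For a recent converse to their bubbling theorem, see \cite{Co}.

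Much less has been published on curved backgrounds in a critical dimension. For wave maps in dimension $2+1$, Gavrus--Jao--Tataru \cite{GJT} proved local well-posedness in $H^s$ for $s>1$, as a step toward the energy critical problem. Lawrie--Oh--Shahshahani \cite{LOS} treated large equivariant maps on the hyperbolic plane.
\end{remark}

\subsection{The small energy input}
The only dispersive statement used in the large data argument is the following one. Here $\D F$ denotes all first covariant derivatives of the coordinate components of $F$.

\begin{theorem}\label{t:small}
There are constants $\eps_0,C,N$ such that for every $\eta\in(0,\frac12)$ there is $\delta>0$ with the following property. Let $g$ be a smooth metric on $\{|t|,|x|\le4\}$ with $\|g-\mink\|_{C^N}\le\delta$. Then smooth data on $\{0\}\times\ball$ with $\|F\|_{L^2(\ball)}\le\eps_0$ have a smooth solution on the cone $\mathcal K_\eta=\{t\ge0,\ t+|x|\le1-\eta\}$. For every interval $I$,
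\begin{equation}\label{e:small}
\int_{\mathcal K_\eta\cap\{t\in I\}}|\D F|^2\le C(|I|+\eta)\Big(1+\int_{\{0\}\times\ball}|\D F|^2\Big).
\end{equation}
\end{theorem}

It is essential that \eqref{e:small} is linear in the higher norm, and that $\eps_0$ and $C$ do not depend on $\eta$.

\subsection{Remarks on the method}
Energy that concentrates at the tip of a light cone either occupies the interior of the cone or collects on its boundary. The first case produces a soliton by the monotonicity argument of \cite{ST,OT4}, which we apply to weak limits of the energy-momentum tensor.

The second case is the one for which \cite{ST,OT4} need a large data theory of energy dispersed solutions. We argue differently. In a suitably boosted frame, the part of the thin shell of energy that can influence a given point has small energy. Finitely many frames suffice, and their number does not grow as the point approaches the tip. Iterating \eqref{e:small} then gives a scale invariant bound for $\D F$, which a thin shell cannot satisfy. Null concentration of \emph{small} energy was excluded for wave maps in \cite{DJKM}, by a channel of energy inequality.

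To prove Theorem~\ref{t:small} we write \eqref{ym} as a Dirac equation for $F$ and remove the quadratic terms by normal forms \cite{Sh}, one dyadic modulation at a time. The low-high parts of these transformations combine into an almost unitary operator. It plays the role of the renormalizations of Tao \cite{Ta} and Rodnianski--Tao \cite{RT}. We use a single space-time norm, a physical space version of the Klainerman--Tataru estimate \cite{KlT} which is square summed over spatial scales. This norm controls $A_0$ in $L^1L^\infty$, so the null frame spaces and the second null structure of \cite{KST,KT} are not needed.

Sections~\ref{s:prelim}--\ref{s:small} prove Theorem~\ref{t:small}. Section~\ref{s:large} contains the large data argument and uses only the statement of that theorem.

\section{Notation, conventions and preliminaries}\label{s:prelim}

\subsection{Notation and conventions}
In Sections~\ref{s:prelim}--\ref{s:small} the metric is $-dt^2+h(t,x)$ on $[0,1]\times\R^4$. Here $h$ is smooth, is Euclidean for $|x|\ge3$, and is close to the Euclidean metric in $C^N$ for a large fixed $N$. We write $\partial$ for the spatial gradient, and $\|\cdot\|$ for the norm of $L^2(\R^4)$ or the operator norm on it.

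The frequencies $\lambda,\mu,\nu\ge1$ are dyadic. The $P_\lambda$ are inhomogeneous Littlewood--Paley projections with real even symbols, and $\tilde P_\lambda$ denotes any fattened version. We write $S^j$ for a pseudodifferential operator of order $j$ whose symbol is uniformly bounded.

All symbols are independent of $(t,x)$ for $|x|\ge3$. They are therefore superpositions of Fourier multipliers times $e^{ik\cdot x}$, with coefficients that decay like a large power of $\brk k$. In particular, our operators preserve dyadic localization up to tails that decay like a large power of the larger frequency. We do not display these tails, and on the right side of an estimate we do not distinguish between comparable dyadic frequencies. This is harmless, since all our frequency weights have fixed polynomial growth.

\subsection{Function spaces}
For $R>0$ let $w_R(x)=\brk{(x-x_0)/R}^{-5/4}$, and set
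\[
M_{\nu,R}(f)=\sup_{x_0}\|w_RP_\nu f\|,\qquad M_{\nu,\infty}(f)=\|P_\nu f\|.
\]
This quantity increases with $R$. With $R$ dyadic, define
\begin{equation}\label{e:norms}
\|f\|_Z^2=\sum_\nu\sum_{R\ge1/\nu}\frac{M_{\nu,R}(f)^2}{\nu R^2},\qquad
\|f\|_*=\sum_\nu\sum_{R\ge1/\nu}(\nu R)^{-1/4}M_{\nu,R}(f).
\end{equation}
Bernstein's inequality gives $\|P_\nu f\|_{L^\infty}\ls\nu^2M_{\nu,1/\nu}(f)$. Hence $M_{\nu,R}\ls(\nu R)^{5/4}M_{\nu,1/\nu}$ for $R<1/\nu$, and summing over all dyadic $R>0$ gives an equivalent norm on $Z$. Operators of order zero are bounded for both norms in \eqref{e:norms}, and
\begin{equation}\label{e:embed}
\|P_\nu f\|_{L^\infty}\ls\nu^{3/2}\|f\|_Z,\qquad \|f\|_Z\ls\|f\|_{H^{1/2}},\qquad \|f\|_*\ls\|f\|^{7/8}\|f\|_Z^{1/8}.
\end{equation}

\subsection{The half-wave propagator}
Let $p(t,x,\xi)$ be real, smooth, even in $\xi$, and equal to $|\xi|_h$ for $|\xi|\ge\frac12$. Let $\mathcal H$ be the self-adjoint part of $\Op(p)$. On pairs $f=(f^+,f^-)$ define
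\[
(\cL f)^\pm=(\partial_t\mp i\mathcal H)f^\pm .
\]
The propagator $U(t,s)$ of $\cL$ is unitary on $L^2$ and bounded on $H^\sigma$ for $0\le\sigma\le4$.

\begin{lemma}\label{l:disp}
For $R,R'\ge1/\nu$, and for weights with arbitrary centers,
\[
\|w_R\tilde P_\nu U(t,s)\tilde P_\nu w_{R'}\|\ls\brk{L}^{-6/5},\qquad L=\frac{|t-s|}{\nu RR'}.
\]
\end{lemma}

\begin{proof}
Up to a smoothing operator, $U(t,s)$ is a Fourier integral operator with phase $(x-y)\cdot\xi+(t-s)q(t,s,x,\xi)$, where $q$ is homogeneous and close to $\pm|\xi|$; see for instance \cite{So}. Apply stationary phase in $\xi/|\xi|$, and then integrate by parts in $|\xi|$. This gives the usual bound
\[
\nu^4\brk{\nu|t-s|}^{-3/2}\brk{\nu\operatorname{dist}(y,\mathcal S)}^{-10}
\]
for the kernel at frequency $\nu$. Here $\mathcal S$ is the section at time $s$ of the light cone with vertex $(t,x)$, which is a small perturbation of a sphere. The integral of this bound over $y$ in a ball of radius $R'$ is $O((\nu/|t-s|)^{3/2}R'^3)$. The same holds in $x$, because $U(t,s)^*=U(s,t)$. By Schur's test, the norm between balls of radii $R$ and $R'$ is $O(\brk L^{-3/2})$. Finally, decompose the weights into dyadic annuli and use $\sum_{j,k\ge0}2^{-5(j+k)/4}\brk{2^{-j-k}L}^{-3/2}\ls\brk L^{-6/5}$.
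\end{proof}

\section{The Coulomb gauge and the normal form}\label{s:nf}

\subsection{Bilinear operators}
We consider operators
\[
\Op(b)(f,g)(x)=\iint e^{ix\cdot(\xi+\eta)}\,b(t,x,\xi,\eta)\big(\hat f(\xi),\hat g(\eta)\big)\,\frac{d\xi\,d\eta}{(2\pi)^8},
\]
and we write $\zeta=\xi+\eta$. A \emph{piece} $\pi$ consists of the following data:
\begin{itemize}
\item dyadic sizes $\lambda_1\le\lambda_2$ and $\nu$ for $\xi$, $\eta$ and $\zeta$;
\item signs $s_1,s_2,s_0$, which select components of $f$, of $g$ and of the output;
\item an angle $\theta$.
\end{itemize}
If $\nu\ge\lambda_2/16$ the piece has \emph{type I}, and we put $\lambda=\lambda_1$ and $\xi'=s_1\xi$. Otherwise it has \emph{type II}; then $\lambda_1\approx\lambda_2$, and we put $\lambda=\nu$ and $\xi'=s_0\zeta$. We require $\theta^2$ to be dyadic, with $\lambda^{-1}\le\theta^2\le1$.

Let $\omega=s_2\eta/|\eta|$ and $\omega'=\xi'/|\xi'|$. The class $S_\pi$ consists of the symbols that are supported at the above frequencies and in $|\omega-\omega'|\ls\theta$, and that have bounded derivatives in the variables
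\begin{equation}\label{e:vars}
t,\quad x,\quad |\xi'|/\lambda,\quad|\eta|/\lambda_2,\quad\omega,\quad(\omega'-\omega)/\theta .
\end{equation}
For $\theta=1$ we simply mean the usual symbol bounds in $(\xi',\eta)$. An operator is \emph{of class $\pi$} if its symbol lies in $(\theta\lambda\lambda_1)^{-1}S_\pi$.

We call $\alpha=(\lambda_1,\lambda,\theta)$ the \emph{label} of $\pi$, and $d=\lambda\theta^2$ its \emph{modulation}. We also set
\[
\kappa=\frac\lambda{\lambda_1},\qquad \varpi_\alpha=\theta\kappa,\qquad R_\alpha=\frac1{\theta\lambda},\qquad \ell=\frac1{\theta\nu}\ls(d\nu)^{-1/2},
\]
and
\[
\beta_\alpha(f)=\theta^{1/2}\kappa\,M_{\lambda_1,R_\alpha}(f),\qquad \beta_d(f)=\sum_{\alpha\text{ of modulation }d}\beta_\alpha(f).
\]

\begin{lemma}\label{l:bil}
Let $\bT$ be of class $\pi$. Then for $0<R\le\infty$,
\begin{align}
M_{\nu,R}(\bT(f,g))&\ls\beta_\alpha(f)\,M_{\lambda_2,\max(R,\ell)}(g),\label{e:bil1}\\
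\|w_R\bT(f,\cdot)w_R^{-1}-\bT(f,\cdot)\|&\ls\theta^{1/8}\kappa\,\|P_{\lambda_1}f\|\min(1,\ell/R).\label{e:bil2}
\end{align}
\end{lemma}

\begin{proof}
We first prove that
\begin{equation}\label{e:bil0}
\|\bT(f,g)\|\ls\beta_\alpha(f)\|g\|,\qquad\|\bT(f,g)\|_{L^\infty}\ls\kappa\,\ell^{-2}\|P_{\lambda_1}f\|\|g\|.
\end{equation}
By superposition we may assume that the symbol is independent of $x$. Partition the directions $\omega$ into caps of size $\theta$. The corresponding parts of $g$ are almost orthogonal, and so are those of the output. On each cap the symbol is a bump function adapted to a product of two boxes. The box in $\xi'$ has sides $\lambda\times(\theta\lambda)^3$, and the box in $\eta$ has sides $\lambda_2\times(\theta\lambda_2)^3$. Expanding in a Fourier series reduces us to a product $m(\xi')m'(\eta)$.

The kernel of $m(D)$ has $L^2$ norm $O(\theta^{3/2}\lambda^2)$ and decays rapidly at the scale $R_\alpha$. In type I this gives $\|m(D)f\|_{L^\infty}\ls\theta^{3/2}\lambda^2M_{\lambda_1,R_\alpha}(f)$. In type II, with $\mathcal Q$ running over a grid of cubes of side $R_\alpha$, it gives
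\[
\|m(D)(P_{\lambda_1}f\,g)\|\ls\theta^{3/2}\lambda^2\Big(\sum_{\mathcal Q}\|P_{\lambda_1}f\,g\|_{L^1(\mathcal Q)}^2\Big)^{1/2}\ls\theta^{3/2}\lambda^2M_{\lambda_1,R_\alpha}(f)\|g\|.
\]
This proves the first bound in \eqref{e:bil0}. The second follows from the Cauchy--Schwarz inequality on the Fourier side, since the boxes at frequencies $\lambda$ and $\nu$ have volumes $\theta^3\lambda^4$ and $\theta^3\nu^4$.

Commuting $\bT(f,\cdot)$ with $x$ differentiates the symbol in $\eta$ at fixed $\xi$, and this maps $S_\pi$ to $\ell S_\pi$. So between cubes of side $\ell$ at distance $j\ell$, both bounds in \eqref{e:bil0} gain a factor $\brk j^{-10}$. If $R\ge\ell$, then $w_R(x)/w_R(y)=1+O(\brk j^{5/4}\ell/R)$ on such a pair of cubes, and \eqref{e:bil1} and \eqref{e:bil2} follow.

Let $R<\ell$. Then \eqref{e:bil1} follows by monotonicity in $R$. For \eqref{e:bil2} only the output in $|x-x_0|\le\ell$ needs attention. For $R\le r\le\ell$, \eqref{e:bil0} and the off-diagonal decay give
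\[
(R/r)^{5/4}\|\bT(f,g)\|_{L^2(|x-x_0|\le r)}\ls(\ell/r)^{5/4}\min\big(\theta^{1/2},(r/\ell)^2\big)\,\kappa\|P_{\lambda_1}f\|\|w_Rg\|.
\]
The first two factors on the right have sum $O(\theta^{3/16})$ over dyadic $r$.
\end{proof}

Suppose that $\bT_d$ is a sum of operators of class $\pi$, one for each piece of modulation $d$. Taking $R=\infty$ in \eqref{e:bil1} gives
\begin{equation}\label{e:bilH}
\|\bT_d(f,g)\|_{H^\sigma}\ls\beta_d(f)\|g\|_{H^\sigma},\qquad0\le\sigma\le4.
\end{equation}

\subsection{The equation in the Coulomb gauge}\label{ss:coul}
Let $A$ be a solution on $[0,T]\times\R^4$, with $T\le1$. We assume that in the temporal gauge $A\in C^\infty([0,T];H^\infty)$ and
\begin{equation}\label{e:data}
\|A(0)\|_{H^1}+\|F(0)\|\le\eps\ll1 .
\end{equation}
The energy inequality gives $\|F(t)\|\ls\eps$. For the rest of this section and in Section~\ref{s:small}, $A$ denotes the spatial part of the connection and $A_0$ its temporal part.

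\begin{lemma}\label{l:coul}
After a gauge transformation we have $\partial_j(\sqrt h\,h^{jk}A_k)=0$, the fields $A$, $\partial A_0$ and $F$ lie in $C^\infty([0,T];H^\infty)$, and $\|A\|_{H^1}+\|A_0\|_{\dot H^1}\ls\eps$.
\end{lemma}

\begin{proof}
We use the continuity method of \cite{U1}, first along the path $sA(0)$ with $0\le s\le1$, and then along $A(t)$. The gauge transformations $O$ are taken with $O-1\in\dot H^1\cap\dot H^{j+1}$, where $j\ge3$.

At a Coulomb connection that is small in $L^4$, the linearized operator $d^*d_A$ is invertible from $\dot H^1\cap\dot H^{j+1}$ to $\dot H^{-1}\cap\dot H^{j-1}$. This gives openness and smooth dependence on the parameter.

The div-curl system gives $\|\partial A\|\ls\eps+\|A\|_{L^4}^2$, so smallness persists. Differentiating the gauge condition and using $\partial_tA=E+d_AA_0$, we get $\|\partial A_0\|+\|\partial_tA\|\ls\eps+\|A\|$. The same argument applies on the first part of the path, so $\|A\|\ls\eps$. Higher norms of $A$ are controlled by the covariant derivatives of $F$. Those of $O$ are then controlled by the formula for a change of gauge. This gives closedness.
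\end{proof}

Regard $\psi=E+B$ as a $\g$-valued form of mixed degree on $\R^4$. The Bianchi identity and \eqref{ym} say that $\D_t\psi=(d_A-d_A^*)\psi$, up to terms of the form $\partial_th\cdot\psi$. In an orthonormal frame this reads
\begin{equation}\label{e:dirac}
\partial_t\psi-\Gamma^j\partial_j\psi=\Gamma^j\ad(A_j)\psi-\ad(A_0)\psi+S^0\psi .
\end{equation}
The matrices $\Gamma^j(t,x)$ are real and symmetric, and $\Gamma^j\Gamma^k+\Gamma^k\Gamma^j=2h^{jk}$. Let $\Pi_\pm(t,x,\xi)=\frac12(1\pm\Gamma^j\xi_j/|\xi|_h)$, with the second term cut off near $\xi=0$, and put
\[
u=(u^+,u^-),\qquad u^\pm=\Op(\Pi_\pm)\psi .
\]
Then $\psi=u^++u^-$. The pair $u$ is \emph{real}, by which we mean that $\overline{u^+}=u^-$. At each time we write
\[
Z=\|u\|_Z,\qquad I_\sigma=\|u\|_{H^\sigma}+\eps\qquad(0\le\sigma\le4).
\]

\begin{proposition}\label{p:eq}
We have $\cL u=\Op(n)(u,u)+r$, where
\begin{equation}\label{e:n}
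n(\hat f,\hat g)=\Pi_{s_0}(\zeta)\,\Gamma^j\ad\big(a_j(\xi)\hat f\big)\,\Pi_{s_2}(\eta)\hat g ,
\end{equation}
restricted to the dyadic pieces with $\lambda\ge128$. Here $a(t,x,\xi)$ is the symbol of a real operator. It is homogeneous of degree $-1$ for $|\xi|\ge1$, and $h^{jk}\xi_ja_k=0$. At each time,
\begin{equation}\label{e:r}
\|r\|_{H^\sigma}\ls(1+Z^2)I_\sigma,\qquad\|r\|_*\ls1+Z^2,\qquad\|\cL u\|_{H^{-1/2}}\ls1+Z .
\end{equation}
\end{proposition}

\begin{proof}
\pfstep{Step 1: Elliptic bounds}
Let $\phi=(\psi,A,\partial A,\partial A_0)$, so that $\|\phi\|\ls\eps$ and $A=S^{-1}\phi$. We have $dA=B-\frac12[A\wedge A]$ and $d^*A=0$. We may also apply $d^*$ to $\partial_tA=E+d_AA_0$ and use the Gauss constraint. Omitting smooth coefficients, we obtain
\[
\Delta_hA=\partial\psi+A\phi+\phi,\qquad\Delta_hA_0=A\phi+\phi .
\]
A parametrix for $\Delta_h$ now gives
\begin{equation}\label{e:ell}
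\begin{gathered}
\phi=S^0\psi+S^{-1}(A\phi+\phi),\\
A-\Op(a)\psi=S^{-2}(A\phi+\phi),\qquad A_0-P_1A_0=S^{-2}(A\phi+\phi).
\end{gathered}
\end{equation}
Here $a(\xi)\psi=-i|\xi|_h^{-2}\iota_\xi B$, which is orthogonal to $\xi$.

We claim that
\begin{equation}\label{e:prod}
\begin{gathered}
\|A\phi\|_{H^{\sigma-1}}\ls\eps\|\phi\|_{H^\sigma},\qquad\|A\phi\|_{H^{\sigma-1/2}}\ls\|\phi\|_Z\|\phi\|_{H^\sigma},\\
\sum_\nu\nu^{-2}\|P_\nu(A\phi)\|_{L^\infty}\ls\|\phi\|_Z^2 .
\end{gathered}
\end{equation}
The first bound is the Sobolev product rule. In the other two, the interactions that are not of high-high type are handled by Bernstein's inequality, because $\lambda^{-3/2}\|P_\lambda\phi\|_{L^\infty}$ has $\ell^2$ norm $O(\|\phi\|_Z)$. For $\mu\gg\nu$ we use instead
\begin{align*}
\|P_\nu(P_\mu A\,\tilde P_\mu\phi)\|&\ls\nu^2\mu^{-1}M_{\mu,1/\nu}(\phi)\|P_\mu\phi\|,\\
\nu^{-2}\|P_\nu(P_\mu A\,\tilde P_\mu\phi)\|_{L^\infty}&\ls\nu^2\mu^{-1}M_{\mu,1/\nu}(\phi)^2 .
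\end{align*}
The first line gains $(\nu/\mu)^{1/2}$ over the required bound. The sum of the second line over both $\mu$ and $\nu$ is $O(\|\phi\|_Z^2)$, by the summation in $R$ in \eqref{e:norms}. This proves \eqref{e:prod}.

From \eqref{e:ell}, \eqref{e:prod} and \eqref{e:embed} we get $\|\phi\|_{H^\sigma}\ls I_\sigma$ and $\|\phi\|_Z\ls Z+\eps$. The last bound in \eqref{e:r} follows, since $A_0-P_1A_0=S^{-1}\phi$ and $P_1A_0$ is bounded. Moreover, $V=(A-\Op(a)\psi,A_0)$ satisfies
\begin{equation}\label{e:V}
\sum_\mu\|P_\mu V\|_{L^\infty}\ls1+Z^2,\qquad\|\partial V\|_{H^{\sigma+1/2}}\ls(1+Z)I_\sigma .
\end{equation}

\pfstep{Step 2: The remainder}
Apply $\Op(\Pi_\pm)$ to \eqref{e:dirac}, and use $\psi=\sum_s\Op(\Pi_s)u^s+S^{-1}\psi$. The symbolic calculus gives
\[
r=S^0u+S^0(V\psi)+\sum_{\pi:\ \theta=1}\bT_\pi(u,u),
\]
with $\bT_\pi$ of class $\pi$. The last sum includes the pieces with $\lambda<128$. Since $\sum_{\theta=1}\beta_\alpha(u)\ls Z$, the first and last terms obey \eqref{e:r}, by \eqref{e:bil1} and \eqref{e:embed}. The $H^\sigma$ bound for $V\psi$ follows from \eqref{e:V} and the first bound in \eqref{e:embed}.

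It remains to estimate $\|V\psi\|_*$. Let $q_1=\|P_1V\|_{L^\infty}$, and let $q_\mu=\mu^{3/2}\|P_\mu V\|$ for $\mu>1$. Then $\|q\|_{\ell^2}\ls1+Z$ and $\|P_\mu V\|_{L^\infty}\ls\mu^{1/2}q_\mu$. There are three cases.
\begin{itemize}
\item Let $\mu\gtrsim\nu$. As in Step 1, $\|P_\nu(P_\mu V\psi)\|\ls(\nu/\mu)q_\mu q'_\mu$ for a sequence with $\|q'\|_{\ell^2}\ls1+Z$.
\item Let $\mu\ll\nu$ and $\mu\nu R^2\le1$. Then
\[
M_{\nu,R}(P_\mu V\psi)\ls(\mu\nu R^2)^{1/2}\,q_\mu\,\frac{M_{\nu,R}(\psi)}{\nu^{1/2}R}.
\]
We fix $\nu R$ and $\mu\nu R^2$, and apply the Cauchy--Schwarz inequality in $\nu$.
\item Let $\mu\ll\nu$ and $\mu\nu R^2>1$. Then $M_{\nu,R}(P_\mu V\psi)\ls\eps\|P_\mu V\|_{L^\infty}$. For fixed $\mu$, the weights $(\nu R)^{-1/4}$ have a bounded sum over this range.
\end{itemize}
Each case contributes $O(1+Z^2)$.
\end{proof}

\subsection{The normal form}

\begin{proposition}\label{p:nf}
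We can write $\Op(n)(u,u)=\sum_{d\ge1}\bN_d(u,u)$, and find operators $\bB_d$ and $\bE_d$ for $d\ge2$, with the following properties.
\begin{enumerate}
\item Each of $d^{-1}\bN_d$, $\bB_d$ and $\bE_d$ is a sum of operators of class $\pi$ over the pieces of modulation $d$. They map real pairs to real pairs, and
\begin{equation}\label{e:hom}
\cL\bB_d(f,g)=\bN_d(f,g)+\bB_d(\cL f,g)+\bB_d(f,\cL g)+\bE_d(f,g).
\end{equation}
\item For real $f$ we have $P_\nu\bB_d(f,g)=\Theta P_\nu g+\bK_{\nu,d}(f,g)$, where both terms vanish unless $d\ls\nu$. The operator $\Theta=\Theta_{\nu,d}[f]$ is skew-adjoint, and its range is localized at frequency $\nu$. Moreover,
\begin{gather}
\|\Theta\|\ls\sum_{\lambda\ge d}(d/\lambda)^{1/4}\|P_\lambda f\|,\qquad\|\Theta\|\ls\beta_d(f),\label{e:Th1}\\
\|[\cL,\Theta]\|\ls d\beta_d(f)+\beta_d(\cL f),\label{e:Th2}\\
\|w_R\Theta w_R^{-1}-\Theta\|\ls\|f\|\min\big(1,(d\nu R^2)^{-1/2}\big),\label{e:Th3}\\
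\|w_R\bK_{\nu,d}(f,g)\|\ls\|f\|\Big(\frac d\nu\Big)^{1/16}\sum_{\mu\gtrsim\nu}\frac\nu\mu M_{\mu,R}(g).\label{e:K}
\end{gather}
\end{enumerate}
\end{proposition}

\begin{proof}
\pfstep{Step 1: The null structure}
Insert Littlewood--Paley projections. Where necessary, interchange the two arguments so that $\lambda_1\le\lambda_2$. An interchanged piece is smaller by a factor $\lambda_1/\lambda_2$, because $a$ then acts on the higher frequency. Let
\[
\Omega=s_0p(\zeta)-s_1p(\xi)-s_2p(\eta).
\]
Suppose that $\lambda\ll\lambda_2$, and that $s_0\ne s_2$ in type I or $s_1=s_2$ in type II. Then $|\Omega|\approx\lambda_2$. We keep such a term as a single piece with $\theta=1$, and call it \emph{nonresonant}.

In all other cases, $\Omega/|\xi'|$ and the homogeneous symbol \eqref{e:n}, normalized to degree zero, are smooth functions of $t,x,\omega,\omega'$ and the ratio $|\xi'|/|\eta|$. This remains true as the ratio tends to zero. We have
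\[
p(\zeta)^2-\big(s_1p(\xi)+s_2p(\eta)\big)^2=2\brk{\xi,\eta}_h-2s_1s_2\,p(\xi)p(\eta),
\]
and a similar identity with the roles of $\xi$ and $\zeta$ exchanged. Hence $\Omega$ vanishes exactly when $s_0\zeta$, $s_1\xi$ and $s_2\eta$ point in the same direction, and $|\Omega|\approx\lambda|\omega-\omega'|^2$ near this set. On this set the two projections in \eqref{e:n} coincide. They are spectral projections of $\Gamma^j\xi_j$, which anticommutes with $\Gamma^ja_j$. So the symbol vanishes there.

Near this set, decompose into regions $|\omega-\omega'|\approx\theta$, ending with the region $|\omega-\omega'|\ls\theta=\lambda^{-1/2}$. Assign the rest to $\theta=1$. The resulting symbols satisfy $n_\pi\in\theta\lambda_1^{-1}S_\pi$, so $d^{-1}\Op(n_\pi)$ is of class $\pi$. For $d\ge2$ we have $|\Omega|\gtrsim d$ on the support, and
\[
b_\pi=i\,n_\pi/\Omega
\]
defines an operator of class $\pi$. For nonresonant pieces it is smaller by a factor $\lambda/\lambda_2$. Summing over the pieces of modulation $d$ defines $\bN_d$ and $\bB_d$. We choose the cutoffs to be invariant under the reversal of all frequencies and signs, so that real pairs are preserved.

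\pfstep{Step 2: The identity \eqref{e:hom}}
The leading symbol of $\cL\bB-\bB(\cL\cdot,\cdot)-\bB(\cdot,\cL\cdot)$ is $-i\Omega b_\pi=n_\pi$. The errors that come from $\partial_tb_\pi$, from applying $\mathcal H$ to the output, and from $\mathcal H-\Op(p)$ are of class $\pi$. The composition with $\Op(p)$ in the two inputs has the symbol
\begin{equation}\label{e:comp}
\int e^{ik\cdot x}\Big(s_1b_\pi(\xi+k,\eta)\,\hat p(k,\xi)+s_2b_\pi(\xi,\eta+k)\,\hat p(k,\eta)\Big)\frac{dk}{(2\pi)^4},
\end{equation}
where $\hat p$ is the Fourier transform of $p$ in $x$. We expand in $k$.

The first order term is a multiple of $Yb_\pi$, where $Y=s_1\partial_xp(\xi)\cdot\partial_\xi+s_2\partial_xp(\eta)\cdot\partial_\eta$. Let $v(\omega)$ be the part of $\partial_xp(\omega)$ tangent to the unit sphere. Since $p$ is even, $Y\omega=v(\omega)$, and in type I also $Y\omega'=v(\omega')$. In type II we have $Y\zeta=s_0\partial_xp(\zeta)-\partial_x\Omega$. So $Y\omega'=v(\omega')+O(\theta^2)$, unless the piece is nonresonant. Thus $Y$ has bounded coefficients in the variables \eqref{e:vars}, and it preserves $S_\pi$.

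In type I, the second order remainders have relative size $\lambda_j/(\theta\lambda_j)^2\le1$. In type II, write $b_\pi=\tilde b(\zeta,\eta)$. The bracket in \eqref{e:comp} becomes
\[
\tilde b(\zeta+k,\eta)\big(s_1\hat p(k,\xi)+s_2\hat p(k,\eta)\big)+s_2\big(\tilde b(\zeta+k,\eta+k)-\tilde b(\zeta+k,\eta)\big)\hat p(k,\eta).
\]
If $s_1\ne s_2$, the factor multiplying $\tilde b(\zeta+k,\eta)$ in the first term is $O(|\zeta|)$. Both remainders then have relative size $1/(\theta^2\nu)\le1$. If $s_1=s_2$, all errors lose at most a factor $\lambda_2/\lambda$, which the nonresonant symbol has to spare.

These expansions are valid when $|k|$ is much smaller than $\theta$ times the frequency being shifted. Otherwise $|k|$ is at least a constant times the square root of that frequency, because $\theta\ge\lambda^{-1/2}$. The decay of $\hat p$ then makes the contribution a negligible tail. This proves (1).

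\pfstep{Step 3: The skew-adjoint part}
We place in $\bK$ every contribution that is $\lambda/\lambda_2$ times an operator of class $\pi$ and type I, together with all pieces of type II, for which $\kappa\approx\lambda/\lambda_2$. By Lemma~\ref{l:bil}, each has norm $O(\theta^{1/8}(\lambda/\lambda_2)\|f\|)$ on the weighted space. Summing over $\lambda\ls\nu$ gives \eqref{e:K}.

This leaves the pieces of type I that have $\lambda\ll\lambda_2$ and $s_0=s_2=s$, and were not interchanged. Their commutators with $P_\nu$ gain a factor $\lambda/\nu$ and go to $\bK$. So their sum may be replaced by $\mathcal TP_\nu g$, where $\mathcal T=\tilde P_\nu\Op(b)(f,\tilde P_\nu\cdot)$. Up to a relative error $\lambda/\nu$, we may evaluate $b$ at $|\xi|/|\eta|=0$. This gives
\[
b(\hat f,\cdot)=\frac{i\,m(\xi,\eta)}{s\,\partial_\eta p(\eta)\cdot\xi-s_1p(\xi)}\;s\ad\big(\partial_{\eta_j}p(\eta)\,a_j(\xi)\hat f^{s_1}(\xi)\big)\Pi_s(\eta),
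\]
where $m$ is a real cutoff. Since $f$ is real, replacing $(\xi,s_1)$ by $(-\xi,-s_1)$ conjugates this expression. So after integrating against $e^{ix\cdot\xi}$ and summing in $s_1$, we obtain $\Pi_s(\eta)$ times $\ad$ of a $\g$-valued function. This is a skew-Hermitian matrix.

Taking the adjoint of the operator also shifts $\eta$ by $\xi$ and by the frequency of the coefficients. These shifts change the symbol by the relative amounts $\lambda/\nu$ and $1/(\theta\nu)\le\lambda/\nu$. Hence $\mathcal T+\mathcal T^*$ contributes only to $\bK$, and we define $\Theta=\frac12(\mathcal T-\mathcal T^*)$.

The bounds \eqref{e:Th1} and \eqref{e:Th3} follow from Lemma~\ref{l:bil}. The bound \eqref{e:Th2} follows from Step 2, since $|\Omega|\ls d$ on these pieces and $[\cL,\mathcal T^*]=[\cL,\mathcal T]^*$.
\end{proof}

\section{The small energy theorem}\label{s:small}

\subsection{The a priori bound}

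\begin{proposition}\label{p:apriori}
Under the assumptions of Section~\ref{ss:coul}, if $\eps$ is small enough, then
\[
\|Z\|_{L^2[0,T]}\ls\eps,\qquad\sup_{[0,T]}I_\sigma\ls I_\sigma(0)\quad(0\le\sigma\le4).
\]
\end{proposition}

By continuity in $T$, we may assume that
\begin{equation}\label{e:boot}
\|Z\|_{L^2[0,T]}\le1 .
\end{equation}
Since $u$ is smooth, there is a dyadic $d_*$ with $\|\bN_{>d_*}(u,u)\|_{H^4}\le\eps$ on $[0,T]$. No constant below depends on $d_*$. We remove the quadratic terms in decreasing order of modulation, by setting
\[
u^{d_*}=u,\qquad u^{d/2}=u^d-\bB_d(u^d,u^d)\quad(2\le d\le d_*).
\]
Write $\Theta_{\nu,d}=\Theta_{\nu,d}[u^d]$, and let
\[
\Lambda_{\nu,R,d}=\Big(1+\frac1d\min\Big(\nu,\frac1{\nu R^2}\Big)\Big)^\gamma,\qquad\gamma=10^{-3}.
\]
Note that $\Lambda_{\nu,R,d}\ls1$ when $d\nu R^2\gtrsim1$, and in particular when $R=\infty$.

\begin{lemma}\label{l:trans}
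Fix $d$. Assume that $\|P_\lambda u^{d'}\|\le c_\lambda$ for all $d'>d$, where $\|c\|_{\ell^2}\ls\eps$.
\begin{enumerate}
\item Let $W$ be a product, over distinct $d'>d$, of factors $(1-\Theta_{\nu,d'})^{\pm1}$ or $e^{\pm\Theta_{\nu,d'}}$. Then $\|w_RWw_R^{-1}\|\ls\Lambda_{\nu,R,d}$.
\item If $f^{d'/2}=f^{d'}-\bB_{d'}(u^{d'},f^{d'})+k^{d'}$ for all $d'>d$, then
\begin{multline}\label{e:trans}
M_{\nu,R}(f^d)\ls\Lambda_{\nu,R,d}\Big(M_{\nu,R}(f^{d_*})+\sum_{d'>d}M_{\nu,R}(k^{d'})\\
+\eps\sum_{d<d'\ls\nu}\Big(\frac{d'}\nu\Big)^{1/16}\sum_{\mu\gtrsim\nu}\frac\nu\mu M_{\mu,R}(f^{d'})\Big).
\end{multline}
\end{enumerate}
\end{lemma}

\begin{proof}
Since $\Theta=\Theta_{\nu,d'}$ is skew-adjoint, each factor has norm at most $1+\|\Theta\|^2$ on $L^2$. By \eqref{e:Th3}, its norm after conjugation by $w_R$ is at most
\[
1+\|\Theta\|^2+C\eps\min\big(1,(d'\nu R^2)^{-1/2}\big).
\]
Only $d'\ls\nu$ contribute, and $\sum_{d'}\|\Theta_{\nu,d'}\|^2\ls\eps^2$ by \eqref{e:Th1}. Multiplying these bounds proves (1) if $C\eps\ll\gamma$. Part (2) follows from (1), \eqref{e:K} and the discrete Duhamel formula for $P_\nu f^d$.
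\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:apriori}]
Steps 1--3 take place at a fixed time.

\pfstep{Step 1: Bounds for $u^d$}
We use frequency envelopes, as in \cite{Ta}. Set
\[
m_{\nu,R}=\sum_\mu\min\big((\mu/\nu)^{10},(\nu/\mu)^{3/4}\big)M_{\mu,R}(u),\qquad z_{\nu,R}=\frac{m_{\nu,R}}{\nu^{1/2}R}.
\]
Then $\sum_{\nu,R}z_{\nu,R}^2\ls Z^2$ and $\sum_\nu\nu^{2\sigma}m_{\nu,\infty}^2\ls\|u\|_{H^\sigma}^2$. Also $m_{\mu,R}\ls(\mu/\nu)^{3/4}m_{\nu,R}$ for $\mu\gtrsim\nu$. We claim that
\begin{equation}\label{e:ud}
M_{\nu,R}(u^d)\ls\Lambda_{\nu,R,d}\,m_{\nu,R}.
\end{equation}
This follows from \eqref{e:trans} by downward induction on $d$. The case $R=\infty$ supplies the hypothesis of Lemma~\ref{l:trans}. Since $\Lambda_{\mu,R,d'}\ls(\mu/d')^\gamma$, the last term in \eqref{e:trans} is $O(\eps\,m_{\nu,R})$, and the induction closes.

Let $W_\nu=(1-\Theta_{\nu,2})(1-\Theta_{\nu,4})\cdots(1-\Theta_{\nu,d_*})$. Solving the recursion backward, we obtain in the same way
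\begin{equation}\label{e:back}
\|w_R(P_\nu u-W_\nu^{-1}P_\nu u^1)\|\ls\eps\,m_{\nu,R}.
\end{equation}
Taking $R=\infty$ shows that $\|u^d\|_{H^\sigma}\ls\|u\|_{H^\sigma}\approx\|u^1\|_{H^\sigma}$.

If a label $\alpha$ has modulation $d'\le d$, then $d\lambda_1R_\alpha^2\ge1$. So \eqref{e:ud} gives
\begin{equation}\label{e:beta}
\beta_\alpha(u^d)\ls d'^{-1/2}\varpi_\alpha^{1/2}z_{\lambda_1,R_\alpha},\qquad\beta_{d'}(u^d)\ls d'^{-1/2}y_{d'},
\end{equation}
for a sequence with $\|y\|_{\ell^2}\ls Z$.

\pfstep{Step 2: The cubic terms}
Define $r^d$ by $\cL u^d=\bN_{\le d}(u^d,u^d)+r^d$. Then $r^{d_*}$ obeys the first two bounds in \eqref{e:r}. By \eqref{e:hom},
\begin{equation}\label{e:rd}
r^{d/2}=r^d-\bB_d(u^d,r^d)-\bB_d(r^d,u^d)+G_d .
\end{equation}
Here, with the argument $(u^d,u^d)$ omitted,
\[
G_d=\bN_{<d}(\bB_d,u^d)-\bB_d(\bN_{\le d},u^d)+\bN_{<d}(u^{d/2},\bB_d)-\bB_d(u^d,\bN_{\le d})-\bE_d .
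\]
Write $G_d=\sum_{d'\le d}G_{d,d'}$ according to the modulation $d'$ of $\bN$, placing $\bE_d$ in $G_{d,d}$. Then $G_{d,d'}$ has frequency $\gtrsim d'$. We claim that
\begin{equation}\label{e:G}
\sum_{d'\le d}(d/d')^{1/16}\|G_{d,d'}\|_{H^\sigma}\ls(1+Z^2)I_\sigma,
\end{equation}
where the sum runs over both $d$ and $d'$.

By \eqref{e:bilH} and \eqref{e:beta}, the third and fourth terms contribute $(d'/d)^{1/2}y_dy_{d'}I_\sigma$, and the fifth contributes $d^{-1/2}y_dI_\sigma$. These are acceptable. The first two terms are bounded by
\[
\min(d_1,d_2)\,\beta_{d_1}\big(\bT_{d_2}(u^d,u^d)\big)\,I_\sigma,\qquad\{d_1,d_2\}=\{d,d'\},
\]
with $\bT_{d_2}$ as in \eqref{e:bilH}.

Fix a piece $\pi$ of modulation $d_2$, with label $\alpha$ and output frequency $\nu$. Fix also a label $\tilde\alpha$ of modulation $d_1$ whose first entry is $\nu$. Put $R=R_{\tilde\alpha}=1/(\nu\varpi_{\tilde\alpha})$ and $R^*=\max(R,\ell)$. Since $d\lambda_2R^2\gtrsim1$, the bound \eqref{e:ud} applies to $M_{\lambda_2,R^*}(u^d)$ without loss. In both types $\kappa\lambda_2\approx\nu$. Hence \eqref{e:bil1} and \eqref{e:beta} give
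\[
\beta_{\tilde\alpha}\big(\bT_\pi(u^d,u^d)\big)\ls(d_1d_2)^{-1/2}(\varpi_{\tilde\alpha}\theta)^{1/2}\frac{R^*}R\,z_{\lambda_1,R_\alpha}z_{\lambda_2,R^*}.
\]
If $R^*>R$, then $R^*/R=\varpi_{\tilde\alpha}/\theta$. This is at most $1/\theta$. It is also $O((d_1/d_2)^{1/2})$, because $d_1\ge\nu\varpi_{\tilde\alpha}^2$ and $d_2\ls\nu\theta^2$. In all cases, therefore,
\begin{equation}\label{e:key}
\min(d_1,d_2)\,\beta_{\tilde\alpha}\big(\bT_\pi(u^d,u^d)\big)\ls(d'/d)^{1/8}(\varpi_{\tilde\alpha}\theta)^{1/4}z_{\lambda_1,R_\alpha}z_{\lambda_2,R^*}.
\end{equation}

To sum this, fix $d_1/d_2$, $\theta$, and the angle and frequency ratio of $\tilde\alpha$. The coefficient in \eqref{e:key} is summable over these choices, even after multiplication by $(d/d')^{1/16}\varpi_{\tilde\alpha}^{-1/8}$. The remaining free parameter is $\nu$ in type I, and $(\lambda_1,\nu)$ in type II. In both cases it is determined, up to boundedly many choices, by either one of the pairs $(\lambda_1,R_\alpha)$ and $(\lambda_2,R^*)$. By the Cauchy--Schwarz inequality the sum is $O(Z^2)$. This proves \eqref{e:G}.

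\pfstep{Step 3: The remainders}
Let
\[
\varrho=\sum_\nu\sum_{R\ge1/\nu}(\nu R)^{-1/4}\sup_{d:\ d\nu R^2\ge1}M_{\nu,R}(r^d),
\]
which is finite by smoothness. For a label $\alpha$ we have $\varpi_\alpha^{-1/4}\beta_\alpha=\kappa^{1/2}(\lambda_1R_\alpha)^{-1/4}M_{\lambda_1,R_\alpha}$. Writing $d(\alpha)$ for its modulation, we get
\begin{equation}\label{e:rho}
\sum_\alpha\varpi_\alpha^{-1/4}\beta_\alpha(r^{d(\alpha)})\ls\varrho .
\end{equation}

Now apply \eqref{e:trans} to \eqref{e:rd}, with $k^d=G_d-\bB_d(r^d,u^d)$. In the range that defines $\varrho$, the factor $\Lambda$ is bounded. The last term in \eqref{e:trans} contributes $O(\eps\varrho)$; to see this, enlarge $R$ by a constant factor and sum over $\nu\ls\mu$. For a source term of frequency $\gtrsim d'$ that is produced at stage $d\ge d'$, we use
\[
\sum_{\nu\gtrsim d'}\ \sum_{\nu R\ge\max(1,(\nu/d)^{1/2})}(\nu R)^{-1/4}\ls1+\log(d/d').
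\]
With \eqref{e:G}, \eqref{e:bilH} and \eqref{e:rho}, this gives $\varrho\ls1+Z^2+\eps\varrho$. Hence $\varrho\ls1+Z^2$.

It follows that $\sum_d\|k^d\|_{H^\sigma}\ls(1+Z^2)I_\sigma$. Apply \eqref{e:trans} again, now with $R=\infty$, to $\sup_d\|P_\nu r^d\|$. Take the $\ell^2$ norm with weight $\nu^\sigma$ and absorb the last term. This gives $\|r^1\|_{H^\sigma}\ls(1+Z^2)I_\sigma$. The term $\bN_1(u^1,u^1)$ is controlled by \eqref{e:bilH} and \eqref{e:beta}. We conclude that
\begin{equation}\label{e:final}
\|\cL u^1\|_{H^\sigma}\ls(1+Z^2)I_\sigma .
\end{equation}
By \eqref{e:boot} and Gronwall's inequality, this proves the bound for $I_\sigma$.

\pfstep{Step 4: The time dependence of $\Theta$}
By \eqref{e:key} and \eqref{e:rho},
\begin{equation}\label{e:Lu}
\sum_\alpha\varpi_\alpha^{-1/8}\beta_\alpha(\cL u^{d(\alpha)})\ls1+Z^2 .
\end{equation}
We also need a bound that is linear in $Z$. The functions $f^d=\cL u^d$ satisfy the recursion of Lemma~\ref{l:trans}, with $k^d=-\bB_d(f^d,u^d)-\bN_d-\bE_d$. Let $\mathcal G=\sup_{\nu,d}\nu^{-1/2}\|P_\nu f^d\|$. Only pieces with $\lambda\ls\nu$ contribute to the frequency $\nu$, and $\beta_\alpha(f^d)\le\varpi_\alpha^{1/2}\lambda^{1/2}\mathcal G$. So \eqref{e:trans}, \eqref{e:beta} and \eqref{e:r} give $\mathcal G\ls1+Z+\eps\mathcal G$. Thus
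\[
\beta_\alpha(\cL u^d)\ls\theta^{-1/2}d^{1/2}(1+Z),\qquad d=d(\alpha).
\]
Take the geometric mean of this bound and the bound from \eqref{e:Lu}, with weights $\frac18$ and $\frac78$. The result contains a factor $\varpi_\alpha^{3/64}$, so it can be summed over the labels of modulation $d$. By \eqref{e:Th2},
\[
\|[\cL,\Theta_{\nu,d}]\|\ls d^{1/2}Z+d^{1/16}(1+Z)^{15/8}.
\]
H\"older's inequality and \eqref{e:boot} now give
\begin{equation}\label{e:slow}
\sum_{d\le d_0}\int_s^t\|[\cL,\Theta_{\nu,d}]\|\ls(d_0|t-s|)^{1/16}\qquad\text{if }d_0|t-s|\le1 .
\end{equation}

\pfstep{Step 5: A unitary renormalization}
Let $O_\nu=e^{-\Theta_{\nu,2}}e^{-\Theta_{\nu,4}}\cdots e^{-\Theta_{\nu,d_*}}$, which is unitary, and let $Y_\nu=O_\nu W_\nu^{-1}$. Let $Y^d$ be the same expression formed with the modulations above $d$ only. Omitting $\nu$, we have $Y^{d/2}=e^{-\Theta_d}Y^d(1-\Theta_d)^{-1}$, and both outer factors have norm at most $1$. Hence $\|Y^d-1\|\ls\sum_{d'>d}\|\Theta_{d'}\|^2$, and
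\[
\|[\cL,Y^{d/2}]\|\le\|[\cL,Y^d]\|+C\|[\cL,\Theta_d]\|\big(\|\Theta_d\|+\|Y^d-1\|\big).
\]
By \eqref{e:Th1}, \eqref{e:Th2}, \eqref{e:beta} and \eqref{e:Lu},
\[
\|[\cL,Y_\nu]\|\ls\sum_d\big(d^{1/2}y_d+\beta_d(\cL u^d)\big)\min\Big(1,\sum_{d'\ge d}d'^{-1/2}y_{d'}\Big)\ls1+Z^2 .
\]
Put $v_\nu=Y_\nu P_\nu u^1$, so that $W_\nu^{-1}P_\nu u^1=O_\nu^*v_\nu$. By \eqref{e:final} and \eqref{e:boot},
\begin{equation}\label{e:v}
\sum_\nu\Big(\|v_\nu(0)\|+\int_0^T\|\cL v_\nu\|\,dt\Big)^2\ls\eps^2 .
\end{equation}

\pfstep{Step 6: The Strichartz estimate}
We claim that for each $\nu$,
\begin{equation}\label{e:str}
\sum_{R\ge1/\nu}\frac1{\nu R^2}\int_0^T\sup_{x_0}\|w_R\tilde P_\nu O_\nu^*(t)U(t,0)f\|^2\,dt\ls\|f\|^2 .
\end{equation}
Granting this, Duhamel's formula, \eqref{e:v} and \eqref{e:back} give $\|Z\|_{L^2}\ls\eps+\eps\|Z\|_{L^2}$. This improves \eqref{e:boot} and completes the proof.

We prove \eqref{e:str} by a $TT^*$ argument in the spirit of \cite{KeT}. Choose arbitrary measurable centers $x_0=x_R(t)$, and set
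\[
\mathcal T_Rf=\nu^{-1/2}R^{-1}w_R\tilde P_\nu O_\nu^*(t)U(t,0)f .
\]
By Schur's test in $R$, it suffices to show that $\mathcal T_R\mathcal T_{R'}^*$ has norm $O((R/R')^{1/20})$ on $L^2_{t,x}$ when $R\le R'$. The kernel of this operator is $(\nu RR')^{-1}$ times
\begin{equation}\label{e:ker}
w_R\tilde P_\nu O_\nu^*(t)\,U(t,s)\,O_\nu(s)\tilde P_\nu w_{R'} .
\end{equation}

Suppose that $L=|t-s|/(\nu RR')\ge1$. Factor $O_\nu=O_{lo}O_{hi}$ at the modulation $d_0=L^{-32}/|t-s|$. Since $O_{lo}$ is unitary, \eqref{e:slow} gives
\[
\|O_{lo}^*(t)U(t,s)O_{lo}(s)-U(t,s)\|\ls L^{-2}.
\]
The operator $O_{hi}$ preserves localization at frequency $\nu$. By Lemma~\ref{l:trans}(1) and duality, moving the two weights past $O_{hi}^*(t)$ and $O_{hi}(s)$ costs
\[
\Lambda_{\nu,R,d_0}\Lambda_{\nu,R',d_0}\ls(L^{66}R'/R)^\gamma .
\]
By Lemma~\ref{l:disp}, the operator \eqref{e:ker} therefore has norm $O((R'/R)^\gamma L^{-9/8})$.

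Now divide $[0,T]$ into intervals of length $\tau=\nu RR'(R'/R)^{1/2}$. By Schur's test in time, the pairs of non-adjacent intervals contribute $O((R'/R)^{\gamma-1/16})$ to $\mathcal T_R\mathcal T_{R'}^*$. On a single interval, $\mathcal T_{R'}$ trivially has norm $O(\tau^{1/2}\nu^{-1/2}/R')=O((R/R')^{1/4})$. Taking $R=R'$ shows that $\mathcal T_R$ is uniformly bounded. For $R<R'$, the pairs of equal or adjacent intervals then contribute $O((R/R')^{1/4})$. This proves \eqref{e:str}.
\end{proof}

\subsection{Proof of Theorem~\ref{t:small}}

\pfstep{Step 1: The metric}
Pass to Gaussian normal coordinates based on $\{t=0\}$, and interpolate the spatial metric with the Euclidean one in $2\le|x|\le3$. The change of coordinates is close to the identity. If $\delta$ is small, it moves points by much less than $\eta$, and $\mathcal K_\eta$ lies in the domain of dependence of $\ball$. So it suffices to extend the data to $\R^4$, solve on $[0,1]$, and prove that
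\begin{equation}\label{e:DF}
\sup_t\|\D F(t)\|\ls\mathcal N:=1+\|\D F\|_{L^2(\ball)}.
\end{equation}

\pfstep{Step 2: Extension of the data}
We use a right inverse of the divergence with conical support, as in \cite{Bo,OT3}. Regard $e$ as a vector density, so that the constraint reads $\partial_je^j+[a_j,e^j]=0$. In the gauge of Theorem~\ref{t:uhl}, elliptic estimates give
\begin{equation}\label{e:ae}
\|a\|_{H^1}+\|e\|_{L^2}\ls\eps_0,\qquad\|a\|_{H^2}+\|e\|_{H^1}\ls\mathcal N .
\end{equation}
Extend $a$ and $e$ smoothly, with support in $\{|x|\le2\}$, keeping these bounds. The defect $f=\partial_je^j+[a_j,e^j]$ is supported in the annulus $1\le|x|\le2$.

Take $\varphi\in C_c^\infty(|x|<\frac12)$ with integral $1$, and let $\mathcal S$ be the operator with kernel
\[
\frac{x-y}{|x-y|^4}\int_0^\infty\varphi\Big(y-r\frac{x-y}{|x-y|}\Big)r^3\,dr .
\]
As a function of $x$, this is a radial field about $y$ with flux $1$. Hence $\operatorname{div}\mathcal S=1$. On functions supported in the annulus, $\mathcal S$ is bounded from $H^{j-1}$ to $H^j(\R^4)$ for every $j\ge0$. By convexity, the resulting fields vanish in $\ball$.

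The map $k\mapsto[a_j,(\mathcal Sk)^j]$ preserves support in the annulus, and it has norm $O(\eps_0)$ on both $H^{-1}$ and $L^2$. We can therefore solve $k+[a_j,(\mathcal Sk)^j]=f$. The solution is smooth, since $a$ is smooth and $\mathcal S$ gains a derivative. Then $(a,e-\mathcal Sk)$ are $H^\infty$ data that satisfy the constraint and \eqref{e:ae}, and that agree with the given data on $\ball$.

\pfstep{Step 3: Conclusion}
Solve in the temporal gauge. By Proposition~\ref{p:apriori} with $\sigma=4$, the curvature stays bounded, so the solution exists on $[0,1]$. In the Coulomb gauge $A$ is small in $L^4$, so $\|\psi\|_{H^1}$ is comparable to the gauge invariant quantity $\|\D_xF\|+\|F\|$. The equation expresses $\D_tF$ in terms of $\D_xF$ and $F$. Hence the case $\sigma=1$ of Proposition~\ref{p:apriori} gives \eqref{e:DF}. \qed

\section{The Dichotomy and the Threshold Theorems}\label{s:large}

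Both main theorems follow from this local statement.

\begin{theorem}\label{t:local}
Let $S$ be a smooth spacelike hypersurface, and let $p\in S$. Let $A$ be a smooth solution of \eqref{ym} in the part of a neighborhood of $p$ that lies strictly to the past of $S$. Then either $A$ extends smoothly to a neighborhood of $p$ after a gauge transformation, or it bubbles off a soliton at $p$.
\end{theorem}

\subsection{Tangent measures}
Use Gaussian coordinates based on $S$, with $p=0$ and $g=\mink$ at $p$. We reverse time, so that $A$ is smooth for $t>0$. Let $g_\tau(z)=g(\tau z)$ and $A_\tau(z)=\tau A(\tau z)$, and let $F_\tau$ be the curvature of $A_\tau$. Then $g_\tau\to\mink$ in $C^\infty_{loc}$ as $\tau\to0$. We write $r=|x|$ and $\mathcal C=\{r<t\}$, and
\[
t_\pm=t\pm r,\qquad\rho=(t_+t_-)^{1/2},\qquad L=\partial_t+\partial_r,\qquad\underline L=\partial_t-\partial_r,\qquad X=\frac{t\partial_t+r\partial_r}\rho .
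\]

By the local energy inequality, the energy in a fixed small ball stays bounded as $t\to0$. By the energy identity, the energy density then converges weakly to a measure $\mu_0$. Let $E_*=\mu_0(\{0\})$.

A \emph{tangent} is a weak-$*$ limit on $\{t>0\}$ of the matrix valued measures $\brk{F_\tau\otimes F_\tau}\,dt\,dx$, along a sequence $\tau\to0$. For a tangent, every quadratic expression in $F$ with continuous coefficients is a measure, and pointwise inequalities between such expressions remain valid. We keep the notation $T$, $|\iota_XF|^2$ and so on for these measures. The set of tangents is weakly compact and invariant under dilations.

\begin{lemma}\label{l:tan}
Every tangent is supported in $\overline{\mathcal C}$, satisfies $\partial^\alpha T_{\alpha\beta}=0$, and has energy $E_*$ on almost every time slice. If $E_*=0$, then $A$ extends smoothly near $p$.
\end{lemma}

\begin{proof}
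Apply the local energy inequality between the times $t$ and $s$, and let $s\to0$. For $1<c_1<c_2$ this gives
\[
\int_{c_1t<r<c_2t}T_{00}(t)\ls\mu_0(0<r\le3c_2t)\to0\qquad\text{as }t\to0 .
\]
It also shows that, up to factors $1+o(1)$, the integral $\int_{r<3t}T_{00}(t)$ lies between $\mu_0(r<t)$ and $\mu_0(r\le5t)$. This proves the claims about the support and the energy. The conservation law passes to the limit.

If $E_*=0$, apply Theorem~\ref{t:small}, rescaled and in the direction of decreasing $t$, to the ball $\{t=\tau,\ r\le3\tau\}$ with $\tau$ small. The resulting solution is smooth near $p$, and it is gauge equivalent to $A$ for $t>0$.
\end{proof}

\subsection{Energy cannot concentrate only on the light cone}

\begin{proposition}\label{p:null}
If every tangent vanishes in the open cone $\mathcal C$, then $E_*=0$.
\end{proposition}

\begin{proof}
\pfstep{Step 1: The energy is outgoing}
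Every tangent satisfies $t_-T=0$. Taking the divergence gives $T(L,\cdot)=0$. Let $e_1,e_2,e_3$ be an orthonormal frame tangent to the spheres. The quantity $T(L,\partial_t)$ controls all null components of $F$ except the $F(\underline L,e_i)$. Hence
\begin{equation}\label{e:dust}
T(V,V)=\mink(L,V)^2\,T_{00}\qquad\text{for every vector }V.
\end{equation}

\pfstep{Step 2: A finite family of frames}
Let $a$ be large, depending only on $E_*$ and $\eps_0$. For $\omega\in\mathbb S^3$ put
\[
V_\omega=(\cosh a,\ \omega\sinh a),\qquad V_\omega^\perp=(\sinh a,\ \omega\cosh a).
\]
Let $(t',x')$ be the boosted coordinates in which $V_\omega=(1,0)$ and $V_\omega^\perp=(0,\omega)$. Fix $1<c<\coth a$, and let
\[
\mathcal X=\{1\le t\le2,\ r\le ct\}.
\]
In the frame given by $\omega$, a point $(t,r\omega)\in\mathcal X$ has the coordinates $(t',s'\omega)$, where
\[
t'=t\cosh a-r\sinh a>0,\qquad t'+s'=(t+r)e^{-a}>0 .
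\]
So $|s'-b|<t'$ for some $b>0$, which means that the point lies in $bV_\omega^\perp+\mathcal C$. By compactness, $\mathcal X$ is a finite union of compact sets $\mathcal X_j\subset b_jV_{\omega_j}^\perp+\mathcal C$, with $b_j>0$.

\pfstep{Step 3: Each frame sees little energy}
Let $R$ be large. In the $j$-th frame consider
\[
\mathcal D_j=\{1\le t'\le2,\ |x'-R^{-1}b_j\omega_j|\le t'\}.
\]
If $R$ is large enough, then $\mathcal D_j\subset\{r<ct,\ \frac12e^{-a}\le t\le3e^a\}$. Because $b_j>0$, the set $\mathcal D_j$ meets the cone $|x'|=t'$ only where $x'\cdot\omega_j>0$. At such points $t\ge t'\cosh a$, and so
\[
|\mink(L,V_{\omega_j})|=t'/t\le1/\cosh a .
\]
By \eqref{e:dust}, every tangent satisfies
\[
\int_{\mathcal D_j}T(V_{\omega_j},V_{\omega_j})\ls e^{-a}E_* ,
\]
with an absolute constant. We choose $a$ so that this is much smaller than $\eps_0^2$. Since $\mathcal D_j$ is compact, the same smallness holds for $A_\tau$ once $\tau\le\tau_0(R)$.

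\pfstep{Step 4: Iteration}
Let $H(\tau)=\int_{\mathcal X}|\D F_\tau|^2$. The constants $C$ below may depend on $a$ and on the finite cover, but not on $R$. By Step 3,
\[
\int_{\mathcal D_j}|\D F_\tau|^2\le CH^*(\tau),\qquad H^*(\tau)=\sup_{\tau/C\le\tau'\le C\tau}H(\tau').
\]
By Chebyshev's inequality, some slice $\{t'=\text{const}\}$ of $\mathcal D_j$ has two properties. The boosted components of $F_\tau$ have $L^2$ norm at most $\eps_0$ on it, and the integral of $|\D F_\tau|^2$ over it is at most $CH^*(\tau)$.

Apply Theorem~\ref{t:small} to this slice, in the direction of decreasing $t'$. Choose $\eta\le1/R$ so small that the cone in that theorem contains $R^{-1}\mathcal X_j$. The hypothesis on the metric holds once $\tau$ is small in terms of $R$. On $R^{-1}\mathcal X_j$, the coordinate $t'$ ranges over an interval of length at most $C/R$. Summing \eqref{e:small} over $j$ and rescaling, we find
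\[
H(\tau/R)=\frac1R\int_{R^{-1}\mathcal X}|\D F_\tau|^2\le\frac C{R^2}\big(1+H^*(\tau)\big)\qquad\text{for }\tau\le\tau_0(R).
\]
Now fix $R$ large. For all small $\tau$ we obtain
\[
H(\tau)\le\tfrac12+\tfrac12\sup_{2\tau\le\tau'\le CR\tau}H(\tau').
\]
Since $H$ is locally bounded for $\tau>0$, it stays bounded as $\tau\to0$.

By Kato's inequality, $|F_\tau|$ is then bounded in $H^1(\mathcal X)$, and hence precompact in $L^2(\mathcal X)$. So every tangent is absolutely continuous in the interior of $\mathcal X$. It is also supported on $\partial\mathcal C$, so it vanishes for $1<t<2$. By Lemma~\ref{l:tan}, $E_*=0$.
\end{proof}

\subsection{Energy inside the cone produces a soliton}
The next lemma is the monotonicity argument of \cite{ST,OT4}, applied to tangents.

\begin{lemma}\label{l:mor}
Suppose that some tangent does not vanish in $\mathcal C$. Then there is a tangent that does not vanish in $\mathcal C$ and satisfies $|\iota_XF|^2=0$ there.
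\end{lemma}

\begin{proof}
In dimension $4+1$ we have $\operatorname{tr}T+T(X,X)=|\iota_XF|^2$. The right side is nonnegative, because $\iota_XF$ is orthogonal to the timelike vector $X$. Hence
\begin{equation}\label{e:mor}
\partial^\alpha(T_{\alpha\beta}X^\beta)=\rho^{-1}|\iota_XF|^2 .
\end{equation}
First use this identity with the vertex of $X$ moved to $(-\delta,0)$. The shifted field is smooth on $\overline{\mathcal C}$ and equals $\partial_t$ at the origin, so its energy tends to $E_*$ as $t\to0$. Integrating and letting $\delta\to0$ gives
\begin{equation}\label{e:mor2}
\int_{\mathcal C}\rho^{-1}|\iota_XF|^2\le E_* .
\end{equation}

Next we show that interior energy persists toward the tip. For $t_0>0$ and large $k$, take a cutoff $\varphi(t_-)$ that vanishes for $t_-\le e^{-k}t_0$, equals $1$ for $t_-\ge t_0/2$, and satisfies $0\le\varphi'\ls1/(kt_-)$. By \eqref{e:mor}, for $t\ge t_0$,
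\begin{equation}\label{e:pers}
\frac d{dt}\int\varphi\,T(\partial_t,X)\le\int\varphi'\,T(L,X).
\end{equation}
We have $2\rho X=t_+L+t_-\underline L$ and $T(L,L)=\sum_i|F(L,e_i)|^2$. Expressing $F(L,e_i)$ through $F(X,e_i)$ and $F(\underline L,e_i)$, we find
\[
\frac{T(L,X)}{t_-}\ls\frac{|\iota_XF|^2}\rho+\frac{t_-^{1/2}}{t_+^{3/2}}\,T_{00}+\frac{T(L,\partial_t)}{\rho}.
\]
Each of the three terms has integral $O(E_*)$ over $\{t\ge t_0,\ 0<t_-\le t_0/2\}$. For the first this is \eqref{e:mor2}, and for the second it follows from the energy bound. For the third, use the identity
\[
\frac d{dt}\int f(t_-)T_{00}=\int f'(t_-)T(L,\partial_t),
\]
with bounded increasing functions $f$ that approximate $(t_-/t_0)^{1/2}$ on $(0,t_0/2]$ and are constant for $t_-\ge\frac34t_0$.

So the right side of \eqref{e:pers} has total integral $O(E_*/k)$ over $t\ge t_0$. By assumption, there are a fixed time interval and a constant $c_0>0$ such that the average of $\int\varphi\,T(\partial_t,X)$ over that interval is at least $c_0$, for all $k$ and all small $t_0$. Fix $k\gg E_*/c_0$. Then
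\[
\frac1{t_0}\int_{\{t_0\le t\le2t_0,\ t_-\ge e^{-k}t_0\}}T_{00}\ge c_1>0\qquad\text{for all small }t_0 .
\]
Dilate by $t_0$ and take a weak limit as $t_0\to0$. The limit is a tangent that does not vanish in $\mathcal C$. The integral in \eqref{e:mor2} is finite and dilation invariant, so the limit satisfies $|\iota_XF|^2=0$ in $\mathcal C$.
\end{proof}

\begin{lemma}\label{l:cpt}
Let $I$ be a compact interval, and let $A_n$ be smooth solutions of \eqref{ym} on $I\times\ball$. Assume that the metrics converge smoothly to $-d\rho^2+\mathcal W(\rho,y)^2dy^2$, where $\mathcal W>0$. Write $F_n=d\rho\wedge E_n+B_n$. Assume that $E_n\to0$ in $L^2(I\times\ball)$, and that $\|B_n(\rho)\|_{L^2(\ball)}\le\eps_2$ for all $\rho$, where $\eps_2$ is a small absolute constant.

Then, along a subsequence and after gauge transformations, $A_n$ and $F_n$ converge in $L^2_{loc}$ in the interior. The limits are a $\rho$-independent smooth harmonic Yang--Mills connection $a$ and its curvature.
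\end{lemma}

\begin{proof}
Put each slice in the gauge of Theorem~\ref{t:uhl}. By the implicit function theorem, this can be done smoothly in $\rho$. Denote the spatial part of the connection by $a_n$, and its $d\rho$ component by $\phi_n$. A further gauge transformation that depends only on $\rho$ arranges that $\phi_n$ has mean zero on each slice.

We have $\partial_\rho a_n=E_n+d_{a_n}\phi_n$, and the left side is orthogonal to $d\phi_n$. Hence
\[
\|\phi_n\|_{H^1}+\|\partial_\rho a_n\|_{L^2}\ls\|E_n\|_{L^2}
\]
on each slice. So along a subsequence, $a_n$ converges in $L^2$, and weakly in $L^2H^1$, to a $\rho$-independent Coulomb connection $a$ with $\|a\|_{H^1}\ls\eps_2$.

Let $b=a_n-a$, and let $\varphi$ be a cutoff supported in the interior. Test \eqref{ym} with the spatial form $\varphi^2b$, whose covariant derivative is bounded in $L^2$. The electric terms, the terms containing $d\varphi$, and the error from replacing the metric by its limit all tend to zero. The factor $\mathcal W$ drops out of the magnetic term by conformal invariance. Since $d_{a_n}b\rightharpoonup0$ in $L^2$, we obtain
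\[
\int\varphi^2\brk{B_n-F[a],\,d_{a_n}b}\,dy\,d\rho\to0 .
\]
Both factors equal $db+O((|a|+|b|)|b|)$. Because $d^*b=0$,
\[
\big\|\varphi(|a|+|b|)|b|\big\|_{L^2}\ls\eps_2\|\varphi b\|_{L^2H^1}\ls\eps_2\|\varphi\,db\|_{L^2}+o(1).
\]
It follows that $\varphi b\to0$ in $L^2H^1$. Hence the curvatures converge, and $a$ is a weak harmonic Yang--Mills connection. It is smooth by Theorem~\ref{t:uhl}.
\end{proof}

When this lemma is applied on overlapping cylinders, the transition functions are bounded in $H^1$. Their limits intertwine smooth $\rho$-independent connections, so they are themselves smooth and $\rho$-independent. The local limits therefore glue to a single harmonic Yang--Mills connection.

The next lemma excludes self-similar solutions. This was first done in \cite{OT4}; we give a short proof by logarithmic convexity.

\begin{lemma}\label{l:liou}
A smooth harmonic Yang--Mills connection on the open unit ball with $\int(1-|y|)^{-1}|F|^2\,dy<\infty$ is flat.
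\end{lemma}

\begin{proof}
Pass conformally to the cylinder $(0,\infty)\times\mathbb S^3$ by setting $s=-\log|y|$, and use the gauge $A_s=0$. Then $\int_0^1s^{-1}\|F(s)\|^2_{L^2}\,ds<\infty$. Theorem~\ref{t:uhl}, applied on balls of radius $s/4$, gives $|F|\ls s^{-3/2}$ as $s\to0$.

Write the self-dual and anti-self-dual parts of $F$ as $ds\wedge f\pm\star f$. Each is $d_A$-closed, so $\partial_sf=\mathcal Af$, where $\mathcal A=\pm\star d_A$. This operator is symmetric on $L^2(\mathbb S^3)$, and its $s$-derivative has norm $O(\|F(s)\|_{L^\infty})$. Let $q(s)=\|f(s)\|_{L^2}^2$. Then
\[
q'=2\brk{\mathcal Af,f},\qquad q''=4\|\mathcal Af\|^2+2\brk{(\partial_s\mathcal A)f,f}.
\]
Suppose that $q(s_0)>0$. For $s\le s_0$, and as long as $q>0$, we get $(\log q)''\ge-Cs^{-3/2}$. Integrating twice shows that $q$ is bounded below by a positive constant on $(0,s_0]$. This contradicts the convergence of $\int_0^1q\,ds/s$.
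\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:local}]
Assume that $A$ does not extend. By Lemma~\ref{l:tan}, Proposition~\ref{p:null} and Lemma~\ref{l:mor}, there are rescalings $A_n=A_{\tau_n}$ such that $\iota_XF_n\to0$ in $L^2_{loc}(\mathcal C)$, and whose tangent does not vanish in $\mathcal C$.

\pfstep{Step 1: The limiting energy measure}
In $\mathcal C$ use coordinates $(\rho,y)$, with $|y|<1$, in which
\[
\mink=-d\rho^2+\frac{4\rho^2}{(1-|y|^2)^2}\,dy^2,\qquad X=\partial_\rho,\qquad\frac t\rho=\frac{1+|y|^2}{1-|y|^2}.
\]
Let $e_n(\rho,y)\,dy$ be the energy density of $A_n$ with respect to $X$ on the slices $\rho=\text{const}$. Up to a factor $1+o(1)$, it equals $\frac12|B_n|^2$, measured in the Euclidean metric $dy^2$, plus a positive multiple of $|E_n|^2$.

By \eqref{e:mor}, both the source and the spatial flux in the identity for this energy are locally $O(|E_n||F_n|)+o(1)|F_n|^2$. So for every test function $\varphi(y)$,
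\begin{equation}\label{e:const}
\frac d{d\rho}\int\varphi\,e_n\,dy\to0\qquad\text{in }L^1_{loc}(d\rho).
\end{equation}
Along a subsequence, $e_n(\rho)\,dy$ therefore converges weakly to a measure $\mu\ne0$ that is independent of $\rho$. The convergence is locally uniform in $\rho$.

For the tangent we have $T(\partial_t,X)=(t/\rho)\,T(X,X)$. Use the multiplier $f(\rho)\partial_t$, where $f$ increases from $0$ to $1$ on $[1,2]$. This gives
\begin{equation}\label{e:weight}
\int\frac{1+|y|^2}{1-|y|^2}\,d\mu\le E_* .
\end{equation}
If $\mu$ had no atoms, Lemma~\ref{l:cpt} would apply, after rescaling, near every point. Then $\mu=\frac12|F|^2dy$ for a harmonic Yang--Mills connection on the unit ball. By \eqref{e:weight} and Lemma~\ref{l:liou}, this would force $\mu=0$. So $\mu$ has an atom $y_0$.

\pfstep{Step 2: Extraction of the soliton}
Fix $0<\eps_3\ll\min(\eps_2^2,\mu(\{y_0\}))$. Choose a closed ball $\ball'$ centered at $y_0$ with $\mu(2\ball'\setminus\{y_0\})<\eps_3/2$. By the Hardy--Littlewood maximal inequality, there are $\rho_n\in[1,2]$ such that
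\begin{equation}\label{e:max}
\sup_{0<s<1/2}\frac1s\int_{|\rho-\rho_n|<s}\int_{2\ball'}|E_n|^2\to0 .
\end{equation}
Let $r_n'$ be the least radius for which some ball centered at a point $y_n\in\ball'$ has $e_n(\rho_n)$-mass $\eps_3$. Then $r'_n\to0$ and $y_n\to y_0$.

Rescale by $r_n'$ about $(\rho_n,y_n)$, normalizing the time variable so that the metrics converge to $\mink$. By \eqref{e:max}, the rescaled electric fields tend to zero in $L^2_{loc}(\R^{1+4})$. At time zero, unit balls in any fixed compact set have energy at most $\eps_3$ for large $n$, with equality for the ball centered at the origin.

The argument for \eqref{e:const} applies to the rescaled solutions. So on bounded time intervals, balls of radius $\frac12$ have energy at most $\eps_3+o(1)$, and the ball of radius $2$ about the origin has energy at least $\eps_3-o(1)$. Lemma~\ref{l:cpt} and a diagonal argument now give a harmonic Yang--Mills connection $Q$ on $\R^4$ with
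\[
\eps_3\le\cE[Q]\le\mu(\{y_0\}).
\]
The rescaled regions lie in a fixed compact subset of $\mathcal C$. In the original time orientation they therefore lie in the chronological past of $p$ for large $n$. So $A$ bubbles off $Q$ at $p$.
\end{proof}

\subsection{The Dichotomy Theorem}

\begin{proof}[Proof of Theorem~\ref{t:dich}]
By uniqueness in the temporal gauge, there is a largest relatively open past set $\mathcal U\subset J^+(\Sigma)$ on which a smooth solution exists. Suppose that $\mathcal Y=J^+(\Sigma)\setminus\mathcal U$ is not empty, and choose $q$ in the chronological future of a point of $\mathcal Y$.

The Lorentzian distance $\operatorname{dist}(\cdot,q)$ attains a positive maximum on the compact set $\mathcal Y\cap J^-(q)$, say at $p$. Choose $q'$ close to $p$ on a maximizing geodesic from $p$ to $q$. Near $p$, the level set of $\operatorname{dist}(\cdot,q')$ through $p$ is a smooth spacelike hypersurface. By the reverse triangle inequality, the points on its past side are farther from $q$ than $p$ is. So they belong to $\mathcal U$. Since $\mathcal U$ is a past set, it contains $J^-(p)\cap J^+(\Sigma)\setminus\{p\}$.

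Apply Theorem~\ref{t:local} at $p$. Suppose that $A$ extends to a neighborhood $\mathcal V$ of $p$. We may put the extension in the temporal gauge and shrink $\mathcal V$ so that, by uniqueness, it agrees with $A$ on $\mathcal U\cap\mathcal V$. By compactness, $J^-(p')\cap J^+(\Sigma)\subset\mathcal U\cup\mathcal V$ for some $p'$ in the chronological future of $p$. This contradicts the maximality of $\mathcal U$. So a soliton bubbles off at $p$.
\end{proof}

\subsection{The Threshold Theorem}
The factor $2$ has the same topological origin as in \cite{LO,OT1}. We use a causal form of the Bogomol'nyi bound, which needs no control at spatial infinity.

\begin{lemma}\label{l:bog}
Let $J$ be the vector field whose flux form is $\frac12\brk{F\wedge F}$. Then the two currents $P_\pm^\alpha=-T^\alpha{}_\beta K^\beta\pm J^\alpha$ are divergence free, and at each point they are future causal or zero.
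\end{lemma}

\begin{proof}
They are divergence free because $K$ is Killing and $\brk{F\wedge F}$ is closed. The vector $-T^\alpha{}_\beta K^\beta$ is future causal or zero, and $g(K,K)\le-1$. So it suffices to prove the pointwise claim when $K$ is a unit vector.

In the rest frame of $K$, the current $P_\pm$ has density $\frac12|E|^2+|B^\pm|^2$, where $B^\pm$ are the self-dual and anti-self-dual parts of $B$. Its component in a unit spatial direction $v$ has modulus
\[
2|\brk{E,\iota_vB^\pm}|\le\sqrt2\,|E||B^\pm|\le\tfrac12|E|^2+|B^\pm|^2 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:thr}]
By time reversal it suffices to consider the future of $\Sigma$. Suppose that a soliton $Q$ bubbles off. Fix $R>0$, and for $0\le s\le1$ consider the discs $\Phi_n(\{t=s,\ |x|\le R\})$. For large $n$ they are spacelike and acausal, and the solution is smooth in their causal past within $J^+(\Sigma)$. By Lemma~\ref{l:bog} and the divergence theorem, the flux of $P_\pm$ through each disc is at most its flux through $\Sigma$, which is $\cE\pm\chi$.

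Now split $F$ into $E$ and $B$ with respect to the normal $\mathbf n$ of the disc. The momentum density has modulus at most $|E||B|$. Minimizing over unit timelike vectors, we obtain
\[
T(K,\mathbf n)\ge\Big(\tfrac14(|E|^2+|B|^2)^2-|E|^2|B|^2\Big)^{1/2}\ge\tfrac12(|B|^2-|E|^2).
\]
Average over $s$, and use the strong convergence in Definition~\ref{d:bubble}. Then let $R\to\infty$ and choose the more favorable sign. This gives
\[
\cE[Q]+|\chi[Q]|\le\cE+|\chi|<2\Egs ,
\]
which contradicts Theorem~\ref{t:gks}. Hence alternative (a) of Theorem~\ref{t:dich} holds.
\end{proof}

\end{document}
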